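\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CX}{\mathcal X}\newcommand{\CY}{\mathcal Y}\newcommand{\CL}{\mathcal L}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\RN}{\mathrm N}
\newcommand{\ord}{\mathrm{ord}}\newcommand{\rank}{\mathrm{rank}}
\newcommand{\diag}{\mathrm{diag}}\newcommand{\lra}{\longrightarrow}
\newcommand{\pair}[1]{\langle #1\rangle}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
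\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Quadratic Twists over Arbitrary Number Fields]
{Quadratic Twists and the Birch--Swinnerton-Dyer Conjecture over Arbitrary Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction and Main Results}

Let $E$ be an elliptic curve over a number field $F$. For a quadratic character $\chi$ of $F$, let $E^\chi$ be the corresponding twist. The conjecture of Birch and Swinnerton-Dyer asserts that the rank of $E^\chi(F)$ equals the order of vanishing of $L(E^\chi,s)$ at $s=1$. A basic problem is to prove this equality for infinitely many twists of a given curve.

Over $\BQ$ the solution has two halves. One first finds twists with $L(E^\chi,1)\neq0$, and then deduces that $E^\chi(\BQ)$ is finite by means of an Euler system. For modular curves, the first half is known over every number field. The second half is open for a general curve as soon as $F$ has a complex place, even for $F=\BQ(i)$. We shall show that, for curves without rational $2$-torsion, the problem can be solved without it.

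\begin{thm}\label{A}
Let $F$ be any number field and $E$ a modular elliptic curve over $F$ with $E(F)[2]=0$. Assume that $E$ has root number $+1$ and that its $2$-Selmer group has even dimension. Then there are infinitely many quadratic characters $\chi$ of $F$ such that
$$\rank_\BZ E^\chi(F)=0=\ord_{s=1}L(E^\chi,s).$$
\end{thm}

\begin{remark}
For $F=\BQ$ this follows from the work of Waldspurger \cite{Wa} and Kolyvagin \cite{Ko}, and the converse theorems in \cite{BT} and \cite{OA1} now give much more. For totally real $F$, see \cite{Zh} and \cite{Lo}. For imaginary quadratic $F$, Loeffler and Zerbes \cite{LZ} obtain the implication from analytic rank zero to rank zero under unproved hypotheses on an eigenvariety.

Over a general number field, the two sides of the equality have been treated separately. Friedberg and Hoffstein \cite{FH} give infinitely many twists of analytic rank zero. Mazur and Rubin \cite{MR} give many twists of rank zero, and Smith \cite{Sm} shows under mild hypotheses that the $2^\infty$-Selmer corank is at most one for a set of twists of density one. The twists of analytic rank zero are not known to have positive density, so these results do not combine to give a single twist with both properties.
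\end{remark}

Theorem \ref{A} can be made more precise. If $E(F)[2]=0$, then $\Gal(F(E[2])/F)$ is $S_3$ or $A_3$. We put $\alpha=1/3$ in the first case and $\alpha=2/3$ in the second.

\begin{thm}\label{B}
Let $E$ be as in Theorem \ref{A}, and let $S_0$ be a finite set of places of $F$. Let $\mathcal G$ be the set of quadratic characters $\chi$, trivial at every place of $S_0$, such that $L(E^\chi,1)\neq0$ and the groups $E^\chi(F)$ and $\Sha(E^\chi/F)[2^\infty]$ are finite.
\begin{enumerate}
\item For large $X$, the number of $\chi\in\mathcal G$ whose conductor has norm at most $X$ is $\gg X/(\log X)^{1-\alpha}$.
\item The set $\mathcal G$ contains a coset $\chi\CY$ of an infinite group $\CY$ of quadratic characters. In particular, $E^\chi$ has rank zero and analytic rank zero over every finite subextension of an infinite multiquadratic extension of $F$.
\end{enumerate}
\end{thm}

\begin{remark}
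Caraiani and Newton \cite{CN} prove modularity for all curves without complex multiplication over $\BQ(\sqrt{-d})$, $d=1,2,3,5$, and over many other imaginary quadratic fields. The case of all imaginary quadratic fields is announced in \cite{OA2}. The two parity assumptions in Theorem \ref{A} can be checked by a finite computation, and the $2$-parity conjecture says that they are equivalent.

We do not prove that $L(E,1)\neq0$ forces $E(F)$ to be finite for a prescribed curve. Our method also says nothing about the odd part of $\Sha$, or about curves with a rational point of order $2$.
\end{remark}

Both theorems come from a statement in which no L-function appears. Let $E$ be any elliptic curve over $F$ with $E(F)[2]=0$. Fix a finite set $S$ of places containing the infinite places, the primes of bad reduction, the primes dividing twice the discriminant of $F$, and a set of primes generating the ideal class group. Call a prime $q\notin S$ {\em silent} if its Frobenius has order $3$ on $E[2]$. Let $\CX$ be the group of quadratic characters that are trivial at every place of $S$ and ramified only at silent primes. Write $r(\chi)$ for the $\BZ_2$-corank of $\Sel_{2^\infty}(E^\chi/F)$.

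\begin{defn}
A function $f:\CX\to\BZ_2$ is an {\em Iwasawa function} if its restriction to every finite subgroup $H\subset\CX$ is a $\BZ_2$-linear combination of homomorphisms $H\to\{\pm1\}$.
\end{defn}

\begin{thm}\label{C}
Assume that $E(F)[2]=0$, and let $\theta$ be a non-zero Iwasawa function on $\CX$. Then there exists $\chi\in\CX$ with
$$\theta(\chi)\neq0\qquad\text{and}\qquad r(\chi)\leq1.$$
\end{thm}

Let us describe the argument. In section 2 we use modular symbols to construct an Iwasawa function $\theta$ which vanishes whenever $L(E^\chi,1)$ does. In section 3 we construct a matrix $M$ of Iwasawa functions such that the cokernel of $M(\chi)$ is dual to $\Sel_{2^\infty}(E^\chi/F)$. A main conjecture would relate $\theta$ to the minors of $M$. We use no relation between them.

Instead, we start at a character where $\theta\neq0$ and $r\geq2$, and we move to another character where $\theta$ and $M$ have changed only by multiples of $2^{j+1}$. For large $j$ this keeps $\theta$ non-zero. If a suitable entry of $M$ changes by an {\em odd} multiple of $2^{j+1}$, then $r$ drops. To find such a character, we take a subgroup $H\subset\CX$ of large rank $m$ and translate it. Keeping the differences of order less than $j$ along $H$ fixed costs $O(m^{j-1})$ congruences. On the other hand, a reciprocity law shows that the differences of $M$ of order $j$ have about $\binom mj$ useful degrees of freedom. A congruence of Chevalley--Warning type then gives the required translate.

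\begin{remark}
Summing over a group of quadratic characters, so as to gain a factor $2$ for each generator, is a device of Zhao \cite{Zhao} and Tian \cite{Ti}. We use it in Lemma \ref{CW}. Over $\BQ$, non-vanishing for twists by silent primes goes back to Ono \cite{On}, and Theorem \ref{Lvalue} and Lemma \ref{large}~(2) are due in substance to Kriz and Nordentoft \cite{KN}. The study of higher differences of Selmer data on cubes of twists, and the comparison of $m^j$ with $m^{j-1}$, come from Smith \cite{Sm}. That silent primes change the first Cassels--Tate pairing through a Frobenius symbol appears in the work of Morgan \cite{Mo}. The new point is Theorem \ref{C}.
\end{remark}

\medskip\noindent{\bf Notations and Conventions}.
Quadratic characters include the trivial character. We regard them as characters of $G_F=\Gal(\bar F/F)$ or of $\BA^\times/F^\times$, where $\BA$ is the ring of adeles of $F$. We write $Q(\chi)$ for the set of primes at which $\chi$ ramifies. The Pontryagin dual of $D$ is $D^\vee$.

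We call $E$ {\em modular} if $L(E,s)=L(\pi,s-\frac12)$, Euler factor by Euler factor, for a cuspidal automorphic representation $\pi$ of $\GL_2(\BA)$ which has trivial central character and is cohomological for the trivial coefficient system. The root number of $E$ is then $\epsilon(\pi,\frac12)$. If $\chi$ is trivial at the places of $S$, then $E^\chi$ is modular and corresponds to $\pi\otimes\chi$.

For a finite subgroup $H\subset\CX$, put
$$G_H=\Hom(H,\{\pm1\}),\qquad \Lambda_H=\BZ_2[G_H].$$
Thus $G_H$ is the Galois group of the extension cut out by $H$, and $\Lambda_H$ is a local ring with residue field $\BF_2$. We view $\Lambda_H$ as a ring of functions on $H$. Then $f$ is an Iwasawa function exactly when $f|_H\in\Lambda_H$ for all $H$. By Fourier inversion, $\Lambda_H$ contains every function with values in $|H|\BZ_2$. For the standard theorems of Galois cohomology we refer to \cite[Chapter I]{Mi}.

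\section{Iwasawa Functions and Central L-values}

In this section we collect some properties of Iwasawa functions, and then attach such a function to the central values $L(E^\chi,1)$. We first need a supply of characters.

For a finite set of places $S'\supset S$, choose a modulus $\mathfrak m(S')$, supported on $S'$ and including the real places, such that every $d\equiv1\bmod\mathfrak m(S')$ is a square at each place of $S'$.

\begin{lem}\label{char}
\begin{enumerate}
\item Let $\mathfrak a$ and $\mathfrak b$ be square-free products of silent primes outside $S'$, lying in the same ray class modulo $\mathfrak m(S')$. Then there is $\chi\in\CX$, trivial at the places of $S'$, such that $Q(\chi)$ consists of the primes dividing exactly one of $\mathfrak a$ and $\mathfrak b$.
\item The number of $\chi\in\CX$ whose conductor has norm at most $X$ is $\gg X/(\log X)^{1-\alpha}$ for large $X$. In particular, $\CX$ is infinite.
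\end{enumerate}
\end{lem}

\begin{proof}
For (1), write $\mathfrak a\mathfrak b^{-1}=(d)$ with $d\equiv1\bmod\mathfrak m(S')$, and take the character of $F(\sqrt d)$.

The silent primes form a Chebotarev set of density $\alpha$. By the Landau--Delange method (see \cite{Se} and \cite[\S4]{MR}), there are $\gg X/(\log X)^{1-\alpha}$ square-free products $\mathfrak a$ of silent primes with norm at most $X$. Fix one such product $\mathfrak b$ in each ray class modulo $\mathfrak m(S)$ which contains any, and apply (1). The resulting map $\mathfrak a\mapsto\chi$ has fibres of bounded size, and the conductor of $\chi$ has norm $O(\RN\mathfrak a)$.
\end{proof}

The Iwasawa functions form a ring which is stable under translation. For $\eta\in\CX$, put
$$\Delta_\eta f(\chi)=f(\chi\eta)-f(\chi).$$
If $g$ is a homomorphism to $\{\pm1\}$, then $\Delta_\eta g=(g(\eta)-1)g$ is $0$ or $-2g$. Hence
\begin{equation}\label{half}
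\tfrac12\Delta_\eta f\ \text{ is an Iwasawa function whenever $f$ is one.}
\end{equation}

The next lemma is a form of the Chevalley--Warning theorem modulo a prime power (compare \cite{Sch}).

\begin{lem}\label{CW}
Let $f_1,\dots,f_a$ be Iwasawa functions, with $a\geq1$, and let $N\geq1$. If $V\subset\CX$ is a subgroup of finite rank $n\geq 2^Na$, then there is $\eta\in V$, $\eta\neq1$, such that
$$f_i(\eta)\equiv f_i(1)\pmod{2^N}\qquad(1\leq i\leq a).$$
\end{lem}

\begin{proof}
Put
$$P(u)=\prod_{k=1}^{2^N-1}(u+k)=(2^N-1)!\binom{u+2^N-1}{2^N-1},\qquad \nu=\ord_2\big((2^N-1)!\big)<2^N.$$
For $u\in\BZ_2$ we have $\ord_2P(u)\geq\nu$. By Lucas' theorem, equality holds if and only if $u\equiv0\pmod{2^N}$. The product $w=\prod_iP(f_i-f_i(1))$ is an Iwasawa function. Orthogonality of characters therefore gives
$$\sum_{\eta\in V}w(\eta)\equiv0\pmod{2^n}.$$
Each term has valuation at least $a\nu$, with equality exactly when $\eta$ satisfies all the congruences. Since $n>a\nu$, the number of such $\eta$ is even. One of them is $\eta=1$, so there is another.
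\end{proof}

\begin{lem}\label{large}
\begin{enumerate}
\item Given finitely many Iwasawa functions and $N\geq1$, there is an infinite subgroup of $\CX$ on which each of them is constant modulo $2^N$.
\item If $f$ is a non-zero Iwasawa function, then there is a finite subgroup $C\subset\CX$ such that $f$ does not vanish identically on any coset of $C$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that the functions are constant modulo $2^N$ on a finite subgroup $H$. Apply Lemma \ref{CW} to all their translates by elements of $H$, with $V$ a subgroup of large rank meeting $H$ trivially. We get $\eta\notin H$ such that the functions are constant modulo $2^N$ on $H\times\pair\eta$. Now iterate.

(2) Choose $N$ with $f\not\equiv0\pmod{2^N}$. By \eqref{half}, there is a largest $k\geq0$ for which some function $\Delta_{\eta_1}\cdots\Delta_{\eta_k}f$ is non-zero modulo $2^N$. By maximality, this function is constant modulo $2^N$, so it vanishes nowhere. We may take $C=\pair{\eta_1,\dots,\eta_k}$.
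\end{proof}

\begin{thm}\label{Lvalue}
Assume that $E$ is modular, that $E(F)[2]=0$, and that $L(E,1)\neq0$. Then there is an Iwasawa function $\theta$ with $\theta(1)\neq0$, such that $L(E^\chi,1)\neq0$ whenever $\theta(\chi)\neq0$.
\end{thm}

\begin{proof}
Let $n$ be the number of infinite places of $F$. Let $Y$ be the adelic locally symmetric space for $\GL_2/F$ of level $U_0(\mathfrak n)$, where $\mathfrak n$ is the conductor of $\pi$. Let $\psi$ be the standard additive character of $\BA/F$. We recall two facts from the theory of modular symbols.

(a) There are a closed, rapidly decreasing $n$-form $\omega$ on $Y$ and a factorizable vector $\varphi\in\pi$, new at every finite place, with the following properties (see \cite{Hi}). For $g\in\GL_2(\BA_f)$, the pull-back of $\omega$ under
$$\BR_{>0}^n\lra Y,\qquad t\longmapsto\diag(t,1)g,$$
is $\varphi(\diag(t,1)g)\bigwedge_vdt_v/t_v$. At a complex place, $\varphi$ is fixed by $\diag(u,1)$ for $|u|=1$. Up to non-zero constants, the Whittaker function of $\varphi$ at $\diag(t,1)$ is $te^{-2\pi t}1_{t>0}$ at a real place, and $|t|^2K_0(4\pi|t|)$ at a complex place.

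(b) The form $\omega$ differs from a compactly supported form by the differential of a rapidly decreasing form \cite[Theorem 5.2]{Bo}. The maps in (a) give proper maps from the quotients of $\BR_{>0}^n$ by suitable groups of units of finite index, and so they define Borel--Moore cycles. The integral of $\omega$ over such a cycle depends only on its class in $H_n^{\mathrm{BM}}(Y,\BZ)$ (see \cite[\S5]{AG}). This homology group is finitely generated.

Let $Q$ be a finite set of silent primes, and fix a uniformizer $\varpi_q$ at each silent prime $q$. Let $x_Q$ be the adele with component $\varpi_q^{-1}$ at $q\in Q$ and $0$ elsewhere. Normalize the Haar measures so that local unit groups have volume one. For $\chi\in\CX$ with $Q(\chi)\subset Q$, put
$$Z_Q(\chi)=\prod_{q\in Q}(\RN q-1)\int_{F^\times\backslash\BA^\times}
\varphi\left(\begin{pmatrix}t&0\\0&1\end{pmatrix}\begin{pmatrix}1&x_Q\\0&1\end{pmatrix}\right)\chi(t)\,d^\times t.$$
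The integrand is invariant under the group of finite unit ideles congruent to $1$ modulo $Q$, whose volume is $\prod_{q\in Q}(\RN q-1)^{-1}$. Split the integral according to the narrow ray classes $\mathfrak c$ modulo $Q$. We obtain
\begin{equation}\label{sum}
Z_Q(\chi)=\sum_{\mathfrak c}\chi(\mathfrak c)I_Q(\mathfrak c).
\end{equation}
Here $I_Q(\mathfrak c)$ is a fixed constant times the integral of $\omega$ over a cycle as in (b), divided by the number of totally positive roots of unity congruent to $1$ modulo $Q$. Thus all the $I_Q(\mathfrak c)$ lie in a finitely generated subgroup $\CL\subset\BC$, which does not depend on $Q$.

On the other hand, $Z_Q(\chi)$ is the central value of a Hecke integral, and so it factors into local integrals. At the places of $S$ the character $\chi$ is trivial. The infinite places contribute a non-zero constant by (a), and a finite place of $S$ contributes its Euler factor times a non-zero constant. A prime outside $S\cup Q$ contributes its Euler factor.

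Let $q\in Q$. The spherical Whittaker function has value $a_{q^k}/\RN q^k$ at $\diag(\varpi_q^k,1)$, where the $a_{q^k}$ are the coefficients of $L(E,s)$. If $\chi$ is ramified at $q$, then only $k=0$ contributes, and we get a non-zero quadratic Gauss sum $\tau_q$. If $\chi$ is unramified at $q$, let
$$L_q=\big(1-a_q\chi_q(\varpi_q)\RN q^{-1}+\RN q^{-1}\big)^{-1}.$$
The term $k=0$ gives $-1$, and the terms $k\geq1$ give $(\RN q-1)(L_q-1)$. Their sum is $L_q\,e_q(\chi)$, where we define, for every $\chi\in\CX$,
$$e_q(\chi)=a_q\chi_q(\varpi_q)-2.$$
Hence, for a constant $\kappa\neq0$ independent of $Q$ and $\chi$,
\begin{equation}\label{euler}
Z_Q(\chi)=\kappa\,L(E^\chi,1)\prod_{q\in Q(\chi)}\tau_q\prod_{q\in Q\setminus Q(\chi)}e_q(\chi).
\end{equation}

Choose a homomorphism $\lambda:\CL\to\BZ$ which is non-zero on $Z_\emptyset(1)=\kappa L(E,1)$. An element of order $3$ in $\GL_2(\BF_2)$ has trace $1$, so $a_q$ is odd for silent $q$. We may therefore define
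$$\theta(\chi)=\lambda(Z_Q(\chi))\prod_{q\in Q}e_q(\chi)^{-1}\in\BZ_2 .$$
By \eqref{euler}, this does not depend on the choice of $Q\supset Q(\chi)$. It is non-zero at $\chi=1$, and it vanishes if $L(E^\chi,1)=0$. Given a finite subgroup $H$, use a single set $Q$ for all $\chi\in H$. Then $\lambda\circ Z_Q$ lies in $\Lambda_H$ by \eqref{sum}, and each $e_q$ is a unit of the local ring $\Lambda_H$. So $\theta|_H\in\Lambda_H$.
\end{proof}

\section{Variation of Selmer Groups}

In this section and the next, $E$ is any elliptic curve over $F$ with $E(F)[2]=0$. We put
$$s=\dim_{\BF_2}\Sel_2(E/F).$$
We first describe the Selmer groups of all twists in $\CX$ by a single matrix. The main result of the section, Theorem \ref{vary}, gives a lower bound for the variation of this matrix under translation.

Let $T$ be the $2$-adic Tate module of $E$, and let $H\subset\CX$ be a finite subgroup. Let $D$ be the Pontryagin dual of a finitely generated $\Lambda_H$-module. The group $G_F$ acts on $D$ through $G_H$, and diagonally on $T\otimes D$. Every finite submodule of $D$ has a filtration with quotients $\BF_2$. For silent $q$, we have $H^0(F_q,E[2])=0$, and so $H^1(F_q,E[2])=0$ by local duality and the local Euler characteristic formula. It follows that
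\begin{equation}\label{vanish}
H^0(F,T\otimes D)=0,\qquad H^1(F_q,T\otimes D)=0\quad\text{for silent }q.
\end{equation}
For $v\in S$, the decomposition group at $v$ acts trivially on $D$. So we have the Kummer sequence, natural in $D$:
$$0\lra E(F_v)\otimes D\lra H^1(F_v,T\otimes D)\lra\Tor(H^1(F_v,E),D)\lra0.$$
Define $\Sel(D)\subset H^1(F,T\otimes D)$ to be the group of classes which lie in $E(F_v)\otimes D$ for all $v\in S$, and are unramified at all non-silent primes outside $S$. This group does not change when $H$ is enlarged. Since $E^\chi\cong E$ over $F_v$ for $v\in S$, we see from \eqref{vanish} that
\begin{equation}\label{special}
\Sel(\BF_2)=\Sel_2(E/F),\qquad \Sel\big((\BQ_2/\BZ_2)(\chi)\big)=\Sel_{2^\infty}(E^\chi/F).
\end{equation}

The functor $D\mapsto H^1(F,T\otimes D)$ is left exact by \eqref{vanish}. So are the functors $\Tor(H^1(F_v,E),D)$ and $\Hom(I_v,T\otimes D)$, where $I_v$ is an inertia group. Hence $\Sel$ is left exact. Put $X_H=\Sel(\Lambda_H^\vee)^\vee$. Writing $D$ as the kernel of a map between finite sums of copies of $\Lambda_H^\vee$, we obtain a natural isomorphism
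\begin{equation}\label{rep}
\Sel(D)=\Hom_{\Lambda_H}(X_H,D).
\end{equation}
In particular, $X_{H'}\otimes_{\Lambda_{H'}}\Lambda_H=X_H$ for $H\subset H'$, and the minimal number of generators of $X_H$ is $s$.

\begin{prop}\label{matrix}
There are an integer $t\geq s$, an $s\times t$ matrix $M$ of Iwasawa functions, and generators $x_1,\dots,x_s$ of the modules $X_H$, compatible as $H$ varies, such that the columns of $M|_H$ generate the relations among the $x_i$. Consequently,
$$M(1)\equiv0\pmod2,\qquad r(\chi)=s-\rank\,M(\chi),\qquad r(\chi)\equiv s\pmod 2.$$
\end{prop}

\begin{proof}
We first bound the number of relations independently of $H$. Let $\Pi$ be the Galois group of the maximal extension of $F$ unramified outside $S$ and the sets $Q(\chi)$, $\chi\in H$. Put $A=T\otimes\Lambda_H^\vee$. This is an injective $\Lambda_H$-module with $\Hom_{\Lambda_H}(\BF_2,A)=E[2]$, so there is a spectral sequence
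$$\Ext^i_{\Lambda_H}(\BF_2,H^k(\Pi,A))\Longrightarrow H^{i+k}(\Pi,E[2]).$$
Its row $k=0$ is zero. Therefore $\Ext^1_{\Lambda_H}(\BF_2,H^1(\Pi,A))$ embeds in $H^2(\Pi,E[2])$. This means that a minimal presentation of $H^1(\Pi,A)^\vee$ has at most $\dim H^2(\Pi,E[2])$ relations. By Tate's Euler characteristic formula,
$$\dim H^2(\Pi,E[2])\leq\dim H^1(\Pi,E[2]).$$
The right side does not depend on $H$, because every class in $H^1(F,E[2])$ is unramified at the silent primes.

The module $X_H$ is the quotient of $H^1(\Pi,A)^\vee$ by the image of
$$\bigoplus_{v\in S}H^1(F_v,E)[2^\infty]^\vee\otimes\Lambda_H,$$
whose number of generators is also independent of $H$. So there is $t\geq s$ such that, for every $H$, a minimal presentation of $X_H$ has at most $t$ relations.

Now write $\CX$ as an increasing union of finite subgroups, and choose presentations inductively. Let $H\subset H'$. By Nakayama's lemma, the chosen generators of $X_H$ lift to generators of $X_{H'}$. The module of relations for $H'$ is generated by $t$ elements, and it maps onto the module of relations for $H$. Two generating $t$-tuples of a module over the local ring $\Lambda_H$ differ by an element of $\GL_t(\Lambda_H)$, and this element lifts to $\GL_t(\Lambda_{H'})$. Thus the matrix chosen for $H$ lifts to a matrix of relations for $H'$. This defines $M$.

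The entries of $M(1)$ are even because the number of generators is minimal. By \eqref{special} and \eqref{rep}, the cokernel of $M(\chi)$ is dual to $\Sel_{2^\infty}(E^\chi/F)$. This gives the formula for $r(\chi)$. Since $M(\chi)\equiv M(1)\pmod 2$, it also shows that $\Sel_{2^\infty}(E^\chi/F)[2]$ has dimension $s$. The quotient of $\Sel_{2^\infty}(E^\chi/F)$ by its divisible part carries the non-degenerate alternating pairing of Cassels, and so $r(\chi)\equiv s\pmod2$.
\end{proof}

Assume now that $s\geq1$. Fix a finite subgroup $H\subset\CX$ and an integer $j\geq1$. Put
$$R=\BF_2[G_H],\qquad R_j=R/I^{j+1},$$
where $I$ is the augmentation ideal of $R$. For $\eta\in\CX$, let $b(\eta)\in R_j^t$ be the image of the first row of $\frac12\Delta_\eta M|_H$. By \eqref{half} and the identity $\Delta_{\eta\eta'}=\Delta_\eta+\Delta_{\eta'}+\Delta_\eta\Delta_{\eta'}$, the map
$$b:\CX\lra R_j^t$$
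is a homomorphism.

\begin{thm}\label{vary}
Assume that the entries of $M|_H$ lie in $2\Lambda_H$. Then
$$\dim_{\BF_2}b(\CX)\geq(s-1)\dim_{\BF_2}R_j.$$
\end{thm}

The proof has two steps. We first show that the vanishing of $b(\eta)$ imposes a relation on the Frobenius elements of the primes in $Q(\eta)$. We then use commutators to violate this relation in many independent ways. Let us set up the notation.

By assumption, $X_H/2X_H$ is free over $R$ on $x_1,\dots,x_s$. So $\Sel(R)$ is free over $R$ on the dual basis $c_1,\dots,c_s$. We represent each $c_i$ by a cocycle with values in $W=E[2]\otimes R$.

Pair two elements of $R$ by taking the coefficient of $1\in G_H$ in their product. Together with the Weil pairing, this gives a perfect symmetric pairing
$$\pair{\ ,\ }:W\times W\lra\BF_2.$$
It is $G_F$-invariant because $G_H$ has exponent $2$, and the elements of $R$ are self-adjoint for it. Let $J\subset R$ be the annihilator of $I^{j+1}$. Then $E[2]\otimes J$ is dual to $W_j=E[2]\otimes R_j$. Put
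$$B=Jc_2\oplus\cdots\oplus Jc_s,\qquad\text{so that}\qquad\dim B=(s-1)\dim R_j.$$
Each $c\in B$ is a cocycle with values in $E[2]\otimes J$, and its class lies in $\Sel(J)$.

For $c\in B$, the class of $c_1\cup c$ in $H^2(F,\BF_2)=\mathrm{Br}(F)[2]$ is locally trivial everywhere. Indeed, at the places of $S$ the Kummer images are orthogonal, at silent primes we have \eqref{vanish}, and at the other primes both classes are unramified. Hence there are continuous cochains $\varepsilon_c:G_F\to\BF_2$ with
$$d\varepsilon_c=c_1\cup c.$$
We choose them to be linear in $c$. Let $F_1/F$ be a finite Galois extension through whose group the action on $W$, the cocycles $c_i$ and the cochains $\varepsilon_c$ all factor. Let $S'$ be the union of $S$ with the set of primes ramified in $F_1$.

If $\gamma\in G_F$ has order $3$ on $E[2]$, then $\gamma-1$ is invertible on $W$. We define a linear form $\phi_\gamma$ on $B$ by
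$$\phi_\gamma(c)=\varepsilon_c(\gamma)+\pair{(\gamma-1)^{-1}c_1(\gamma),\,c(\gamma)}.$$
It depends only on the image of $\gamma$ in $\Gal(F_1/F)$.

\begin{lem}\label{recip}
Let $\eta\in\CX$ be trivial at the places of $S'$, with $Q(\eta)\neq\emptyset$. For each $q\in Q(\eta)$, let $\gamma_q\in G_F$ be a Frobenius element at $q$. If $b(\eta)=0$, then
$$\sum_{q\in Q(\eta)}\phi_{\gamma_q}=0.$$
\end{lem}

\begin{proof}
The characters in $H$ are unramified outside $S'$, so $\eta\notin H$. Put $H'=H\times\pair\eta$, and write $G_{H'}=G_H\times\pair\sigma$ accordingly. Then
$$M|_{H'}=M|_H-(\sigma-1)\cdot\tfrac12\Delta_\eta M|_H.$$
By our assumptions, the first row of this matrix maps to zero in $R_j[\sigma]=R_j\otimes\BF_2[\pair\sigma]$. So there is a homomorphism $X_{H'}\to R_j[\sigma]$ sending $x_1$ to $1$ and the other $x_i$ to $0$. By \eqref{rep}, it gives a class in $\Sel(R_j[\sigma])$ which lifts the image $\bar c_1$ of $c_1$ in $\Sel(R_j)$.

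Represent this class by a cocycle $\bar c_1+(\sigma-1)\xi$, where $\xi$ is a cochain with values in $W_j$. Regard $\eta$ as a homomorphism $G_F\to\BF_2$. The cocycle condition then reads $d\xi=\eta\cup\bar c_1$. It follows that, for $c\in B$,
$$u=\xi\cup c+\eta\cup\varepsilon_c$$
is a $2$-cocycle with values in $\BF_2$. We compute its local invariants.

Let $v\in S'$. Then $\eta$ vanishes on the decomposition group at $v$, so there $\xi$ is a cocycle and $u=\xi\cup c$. Moreover, $\xi$ satisfies the local condition at $v$ defining $\Sel(R_j)$. So the invariant is zero, for the same reasons as for $c_1\cup c$.

Let $v\notin S'\cup Q(\eta)$. Then all the cochains involved factor through the unramified quotient of the decomposition group at $v$. The invariant is again zero.

Let $v=q\in Q(\eta)$, and restrict to the decomposition group containing $\gamma_q$. There we have $c_1=da$, with $a=(\gamma_q-1)^{-1}c_1(\gamma_q)$. Let $\bar a$ be the image of $a$ in $W_j$. Then $\xi+\eta\cup\bar a$ is a cocycle, and hence a coboundary by \eqref{vanish}. Therefore $u$ is cohomologous to
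$$\eta\cup(a\cup c+\varepsilon_c).$$
The second factor has zero coboundary. So it is an unramified character, and its value at $\gamma_q$ is $\phi_{\gamma_q}(c)$. Since $\eta$ is ramified at $q$, the invariant is $\frac12\phi_{\gamma_q}(c)\in\frac12\BZ/\BZ$.

The lemma follows because the local invariants of $u$ add up to zero.
\end{proof}

Let $\Gamma\subset G_F$ be the kernel of the action on $W$. The restrictions of our cocycles to $\Gamma$ are $G_F$-equivariant homomorphisms. For $g,h\in\Gamma$, define a linear form on $B$ by
$$\beta_{g,h}(c)=\pair{c_1(g),c(h)}+\pair{c_1(h),c(g)}.$$

\begin{lem}\label{span}
The forms $\beta_{g,h}$ span the dual space of $B$.
\end{lem}

\begin{proof}
The primes in $S$ generate the class group, so every non-trivial element of $\CX$ ramifies at a silent prime. The field cut out by $H$ is therefore linearly disjoint from $F(E[2])$, and
$$G_F/\Gamma=\Gal(F(E[2])/F)\times G_H.$$
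This group has a normal subgroup of order $3$ with no non-zero fixed vector in $W$ or in $E[2]$. Hence restriction to $\Gamma$ is injective on both $H^1(F,W)$ and $H^1(F,E[2])$.

The image $c_1(\Gamma)$ is stable under $G_F$, so it is an $R$-submodule of $W$. The reduction of $c_1$ modulo $I$ is a non-zero class in $\Sel_2(E/F)$, and $E[2]$ is irreducible. So $c_1(\Gamma)$ maps onto $W/IW=E[2]$. By Nakayama's lemma, $c_1(\Gamma)=W$.

Suppose that $c\in B$ is killed by every $\beta_{g,h}$. We must show that $c=0$. If $h\in\Gamma$ and $c_1(h)=0$, then $c(h)$ is orthogonal to $c_1(\Gamma)=W$, and so $c(h)=0$. Thus on $\Gamma$ we have $c=\rho\circ c_1$, for some
$$\rho\in\End_{G_F}(W)=\End_{G_F}(E[2])\otimes R.$$
The vanishing of all $\beta_{g,h}(c)$ now says that $\rho$ is self-adjoint.

We claim that $\rho\in R$. This is clear if $\End_{G_F}(E[2])=\BF_2$. Otherwise this ring is $\BF_2[\zeta]$ with $\zeta$ of order $3$, and the adjoint of $\zeta$ is $\zeta^{-1}=\zeta+1$. So $\rho_0+\zeta\rho_1$, with $\rho_0,\rho_1\in R$, is self-adjoint only if $\rho_1=0$. This proves the claim.

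Since restriction to $\Gamma$ is injective, we get $c=\rho c_1$ in $\Sel(R)$. But $B\cap Rc_1=0$, and so $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vary}]
Fix $\gamma\in G_F$ of order $3$ on $E[2]$. For $g,h\in\Gamma$, put $z=g^{-1}h^{-1}gh$. Then $z$ acts trivially on $W$, and every $c_i$ vanishes at $z$. The equation $d\varepsilon_c=c_1\cup c$ gives
$$\varepsilon_c(yz)=\varepsilon_c(y)+\varepsilon_c(z)\quad(y\in G_F),\qquad
\varepsilon_c(gh)+\varepsilon_c(hg)=\beta_{g,h}(c).$$
Taking $y=hg$, we find that $\varepsilon_c(z)=\beta_{g,h}(c)$. Taking $y=\gamma$, we then obtain
\begin{equation}\label{comm}
\phi_\gamma+\phi_{\gamma z}=\beta_{g,h}.
\end{equation}

By Lemma \ref{span}, the dual of $B$ has a basis $\beta_{g_k,h_k}$, $1\leq k\leq\dim B$. Let $z_k$ be the corresponding commutators. Let $F_2$ be the compositum of $F_1$ with the ray class field modulo $\mathfrak m(S')$. By Chebotarev's theorem, there are primes $q_k,q_k'\notin S'$, all distinct, having Frobenius elements $\gamma$ and $\gamma z_k$ respectively in $\Gal(F_2/F)$. These primes are silent. Since $z_k$ is a commutator, $q_k$ and $q_k'$ lie in the same ray class. So Lemma \ref{char} gives $\eta_k\in\CX$, trivial at the places of $S'$, with $Q(\eta_k)=\{q_k,q_k'\}$.

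Let $\eta$ be the product of a non-empty set of the $\eta_k$. By \eqref{comm}, the sum in Lemma \ref{recip} is a non-empty sum of distinct basis elements, so it is not zero. Hence $b(\eta)\neq0$. The elements $b(\eta_k)$ are therefore linearly independent.
\end{proof}

\section{Reduction of Selmer Coranks}

We now show that a Selmer corank which is at least two can be lowered without leaving the support of a given Iwasawa function.

\begin{thm}\label{drop}
Assume that $E(F)[2]=0$ and $r(1)\geq2$. Let $\theta$ be an Iwasawa function with $\theta(1)\neq0$. Then there is $\chi\in\CX$ such that $\theta(\chi)\neq0$ and $r(\chi)<r(1)$.
\end{thm}

\begin{proof}
Write $r=r(1)$. We may change the generators and relations in Proposition \ref{matrix} by constant invertible matrices over $\BZ_2$. So we may assume that
$$M(1)=\begin{pmatrix}0&0\\0&M_0\end{pmatrix},$$
where $M_0$ is a square matrix of size $s-r$ with $\det M_0\neq0$. If $s=r$, we put $\det M_0=1$. Fix $j\geq1$ with
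\begin{equation}\label{depth}
j\geq\ord_2\theta(1),\qquad j\geq\ord_2\det M_0.
\end{equation}
For an integer $m\geq j$, put $e=\sum_{i<j}\binom mi$. Since $e=O(m^{j-1})$, we can fix $m$ so large that
\begin{equation}\label{count}
\binom mj-te\ \geq\ 2^{j+2}(st+1)e.
\end{equation}
Let $\mathcal F$ be the list of $st+1$ Iwasawa functions consisting of $\theta$ and the entries of $M$.

\medskip\noindent{\em Step 1: choice of a subgroup.}
By Lemma \ref{large}~(1), there is a subgroup $H=\pair{\chi_1,\dots,\chi_m}$ of rank $m$ such that
\begin{equation}\label{const}
f(\chi)\equiv f(1)\pmod{2^{m+j+2}}\qquad(f\in\mathcal F,\ \chi\in H).
\end{equation}
By Fourier inversion, the entries of $M|_H-M(1)$ lie in $2^{j+2}\Lambda_H$. As $M(1)\equiv0\pmod2$, Theorem \ref{vary} applies to $H$.

Let $g_1,\dots,g_m$ be the basis of $G_H$ dual to the $\chi_i$. For $U\subset\{1,\dots,m\}$, put
$$\chi_U=\prod_{i\in U}\chi_i,\qquad y_U=\prod_{i\in U}(g_i-1).$$
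The $y_U$ form a $\BZ_2$-basis of $\Lambda_H$, and those with $|U|\leq j$ give an $\BF_2$-basis of $R_j$. The value $y_U(\chi_{U'})$ is $(-2)^{|U|}$ if $U\subset U'$, and is $0$ otherwise. So if $h\in\Lambda_H$ has coefficient $h_U$ at $y_U$, then M\"obius inversion gives
\begin{equation}\label{mob}
\sum_{U'\subset U}(-1)^{|U|-|U'|}h(\chi_{U'})=(-2)^{|U|}h_U.
\end{equation}

\medskip\noindent{\em Step 2: choice of a translate.}
Let $b'(\eta)$ be obtained from $b(\eta)\in R_j^t$ by keeping only the first $t-(s-r)$ components, and in each of them only the coefficients of the $y_U$ with $|U|=j$. We have discarded at most $(s-r)\binom mj+te$ coordinates. By Theorem \ref{vary} and the assumption $r\geq2$,
$$\dim b'(\CX)\geq(s-1)\binom mj-(s-r)\binom mj-te\geq\binom mj-te.$$
By \eqref{count}, there is a subgroup $V\subset\CX$ of rank $2^{j+2}(st+1)e$ on which $b'$ is injective.

Apply Lemma \ref{CW} to $V$, with $N=j+2$, and to the $(st+1)e$ functions $\eta\mapsto f(\chi_{U'}\eta)$, where $f\in\mathcal F$ and $|U'|<j$. We obtain $\eta\in V$, $\eta\neq1$, such that
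\begin{equation}\label{low}
\Delta_\eta f(\chi_{U'})\equiv0\pmod{2^{j+2}}\qquad(f\in\mathcal F,\ |U'|<j).
\end{equation}
We also have $b'(\eta)\neq0$. So there are a set $U$ with $|U|=j$ and an index $k\leq t-(s-r)$ such that the coefficient of $y_U$ in $\frac12\Delta_\eta M_{1k}|_H$ is odd.

\medskip\noindent{\em Step 3: the character $\chi=\chi_U\eta$.}
For $f\in\mathcal F$, let $f^*\in\BZ_2$ be the coefficient of $y_U$ in $\frac12\Delta_\eta f|_H$. Apply \eqref{mob} to $h=\Delta_\eta f|_H$. By \eqref{low}, the terms with $U'\neq U$ vanish modulo $2^{j+2}$. Using \eqref{const}, we conclude that
$$f(\chi)\equiv f(1)+2^{j+1}f^*\pmod{2^{j+2}}.$$
Taking $f=\theta$, we see from \eqref{depth} that $\theta(\chi)\neq0$. Taking for $f$ the entries of $M$, we get
$$M(\chi)=M(1)+2^{j+1}M',$$
where $M'$ has entries in $\BZ_2$ and $M'_{1k}$ is odd.

Consider the minor of $M(\chi)$ formed by the first row and the last $s-r$ rows, and by the $k$-th column and the last $s-r$ columns. Its first row is divisible by $2^{j+1}$. After this factor is removed, the minor is congruent to $M'_{1k}\det M_0$ modulo $2^{j+1}$. By \eqref{depth} it is not zero. Hence $\rank\,M(\chi)\geq s-r+1$, that is, $r(\chi)\leq r-1$.
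\end{proof}

\section{Proof of Main Results}

It remains to deduce Theorems \ref{C}, \ref{B} and \ref{A}.

\begin{proof}[Proof of Theorem \ref{C}]
Among the characters at which $\theta$ is non-zero, choose $\chi_0$ with $r(\chi_0)$ minimal. Suppose that $r(\chi_0)\geq2$. Let $\CX'$ be the group attached to the curve $E^{\chi_0}$ and the set $S\cup Q(\chi_0)$. Since $E^{\chi_0}[2]=E[2]$, this is a subgroup of $\CX$. The function $\chi\mapsto\theta(\chi_0\chi)$ is an Iwasawa function on $\CX'$ which is non-zero at $1$. Theorem \ref{drop} gives $\chi\in\CX'$ with $\theta(\chi_0\chi)\neq0$ and $r(\chi_0\chi)<r(\chi_0)$. This contradicts the choice of $\chi_0$.
\end{proof}

To apply Theorem \ref{Lvalue}, we need one twist with non-zero central value.

\begin{lem}\label{seed}
Let $E$ be as in Theorem \ref{A}. Then there is a quadratic character $\chi_0$, trivial at every place of $S$, such that $L(E^{\chi_0},1)\neq0$ and $\Sel_2(E^{\chi_0}/F)$ has even dimension.
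\end{lem}

\begin{proof}
We use the following result of Friedberg and Hoffstein \cite[Theorem B]{FH}. Let $\pi$ be a self-dual cuspidal representation of $\GL_2(\BA)$ with $\epsilon(\pi,\frac12)=1$, and let $S$ be any finite set of places. Then $L(\pi\otimes\chi_0,\frac12)\neq0$ for infinitely many quadratic characters $\chi_0$ which are trivial at the places of $S$. Take one of them, corresponding to $F(\sqrt d)$.

Kramer's congruence (\cite{Kr}; see \cite[Theorem 2.8, Lemmas 2.10 and 2.11]{MR}) gives
$$\dim\Sel_2(E^{\chi_0}/F)\equiv\dim\Sel_2(E/F)+\sum_{v\in Q(\chi_0)}\dim E(F_v)[2]\pmod2.$$
Let $\delta$ be the discriminant of a Weierstrass equation for $E$. For $v\notin S$, the valuation of $\delta$ at $v$ is even, and $\dim E(F_v)[2]$ is odd exactly when $\delta$ is not a square in $F_v$. So the parity of the sum is given by the product of Hilbert symbols
$$\prod_{v\notin S}(\delta,d)_v=\prod_{v\in S}(\delta,d)_v=1.$$
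The sum is therefore even.
\end{proof}

\begin{proof}[Proof of Theorems \ref{B} and \ref{A}]
Take $S\supset S_0$. We may replace $E$ by the twist in Lemma \ref{seed} and enlarge $S$, since this changes the norms of conductors only by a bounded factor. So we may assume that $L(E,1)\neq0$ and that $s$ is even.

Let $\theta$ be the function of Theorem \ref{Lvalue}, and $M$ the matrix of Proposition \ref{matrix}. By Theorem \ref{C}, there is $\chi_0\in\CX$ with $\theta(\chi_0)\neq0$ and $r(\chi_0)\leq1$. Since $r(\chi_0)\equiv s\pmod2$, we have $r(\chi_0)=0$. So some $s\times s$ minor $\mu$ of $M$ is non-zero at $\chi_0$, where we put $\mu=1$ if $s=0$. Then
$$f=\theta\mu$$
is an Iwasawa function with $f(\chi_0)\neq0$. If $f(\chi)\neq0$, then $L(E^\chi,1)\neq0$ and $\Sel_{2^\infty}(E^\chi/F)$ is finite. Hence $E^\chi(F)$ and $\Sha(E^\chi/F)[2^\infty]$ are finite, and $\chi\in\mathcal G$.

By Lemma \ref{large}~(2), there is a finite subgroup $C\subset\CX$ such that $\mathcal G$ meets every coset of $C$ in $\CX$. Multiplication by an element of $C$ changes the norm of a conductor by a bounded factor. So part (1) of Theorem \ref{B} follows from Lemma \ref{char}~(2).

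Finally, apply Lemma \ref{large}~(1) to the function $\chi\mapsto f(\chi_0\chi)$, with $N>\ord_2f(\chi_0)$. We obtain an infinite subgroup $\CY$ with $\chi_0\CY\subset\mathcal G$. If $K/F$ is cut out by a finite subgroup $H\subset\CY$, then
$$\rank_\BZ E^{\chi_0}(K)=\sum_{\chi\in H}\rank_\BZ E^{\chi_0\chi}(F)=0,\qquad
L(E^{\chi_0}/K,1)=\prod_{\chi\in H}L(E^{\chi_0\chi},1)\neq0.$$
This proves part (2). Theorem \ref{A} follows from either part.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} A. Ash and D. Ginzburg, {\em $p$-adic $L$-functions for $\GL(2n)$}, Invent. Math. 116 (1994).

\bibitem{Bo} A. Borel, {\em Stable real cohomology of arithmetic groups II}, in Manifolds and Lie Groups, Progr. Math. 14, Birkh\"auser, 1981.

\bibitem{BT} A. Burungale and Y. Tian, {\em A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.

\bibitem{CN} A. Caraiani and J. Newton, {\em On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.

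\bibitem{FH} S. Friedberg and J. Hoffstein, {\em Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. 142 (1995).

\bibitem{Hi} H. Hida, {\em On the critical values of $L$-functions of $\GL(2)$ and $\GL(2)\times\GL(2)$}, Duke Math. J. 74 (1994).

\bibitem{Ko} V. A. Kolyvagin, {\em Euler systems}, in The Grothendieck Festschrift II, Progr. Math. 87, Birkh\"auser, 1990.

\bibitem{Kr} K. Kramer, {\em Arithmetic of elliptic curves upon quadratic extension}, Trans. Amer. Math. Soc. 264 (1981).

\bibitem{KN} D. Kriz and A. C. Nordentoft, {\em Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.

\bibitem{LZ} D. Loeffler and S. L. Zerbes, {\em On the Birch--Swinnerton-Dyer conjecture for modular abelian surfaces}, arXiv:2110.13102.

\bibitem{Lo} M. Longo, {\em On the Birch and Swinnerton-Dyer conjecture for modular elliptic curves over totally real fields}, Ann. Inst. Fourier 56 (2006).

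\bibitem{MR} B. Mazur and K. Rubin, {\em Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. 181 (2010).

\bibitem{Mi} J. S. Milne, {\em Arithmetic Duality Theorems}, second edition, 2006.

\bibitem{Mo} A. Morgan, {\em Hasse principle for Kummer varieties in the case of generic $2$-torsion}, arXiv:2309.02374.

\bibitem{On} K. Ono, {\em Nonvanishing of quadratic twists of modular $L$-functions and applications to elliptic curves}, J. reine angew. Math. 533 (2001).

\bibitem{OA1} OpenAI, {\em The Selmer converse for elliptic curves at every prime}, preprint, 2026.

\bibitem{OA2} OpenAI, {\em Modularity of elliptic curves over imaginary quadratic fields}, preprint, 2026.

\bibitem{Sch} S. H. Schanuel, {\em An extension of Chevalley's theorem to congruences modulo prime powers}, J. Number Theory 6 (1974).

\bibitem{Se} J.-P. Serre, {\em Divisibilit\'e de certaines fonctions arithm\'etiques}, Enseign. Math. 22 (1976).

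\bibitem{Sm} A. Smith, {\em The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, arXiv:2207.05674 and arXiv:2207.05143.

\bibitem{Ti} Y. Tian, {\em Congruent numbers and Heegner points}, Cambridge J. Math. 2 (2014).

\bibitem{Wa} J.-L. Waldspurger, {\em Correspondances de Shimura et quaternions}, Forum Math. 3 (1991).

\bibitem{Zh} S.-W. Zhang, {\em Heights of Heegner points on Shimura curves}, Ann. of Math. 153 (2001).

\bibitem{Zhao} C. Zhao, {\em A criterion for elliptic curves with lowest $2$-power in $L(1)$}, Math. Proc. Cambridge Philos. Soc. 121 (1997).

\end{thebibliography}

\end{document}
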